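# Integrable approximations of zero entropy homeomorphisms on surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be an area-preserving homeomorphism of a closed oriented surface, of any genus and in any orientation-preserving isotopy class. We prove that if $f$ has zero topological entropy, then it is a uniform limit of integrable diffeomorphisms. This answers a question of Katok for surface maps in the $C^0$ topology. Along the way, we show that every Dehn twist in the Nielsen–Thurston decomposition of $f$ is carried by infinitely many disjoint periodic annuli.

## 1. Introduction

### 1.1. Main result

In all that follows, $S$ is a closed connected oriented surface, equipped with a smooth area form and a metric of constant curvature. All homeomorphisms preserve the orientation, and those which preserve the area are called *conservative*.

A $C^\infty$ diffeomorphism is *integrable* if it preserves some smooth area form and some non-constant Morse–Bott function. Outside finitely many level sets, the surface is then foliated by periodic circles whose return maps are conjugate to rotations. Such a map has zero topological entropy. Katok asked whether, conversely, every low-dimensional conservative system with zero entropy is a limit of integrable systems ([Kat], Problem 1).

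**Theorem 1.** *Every conservative homeomorphism of $S$ with zero topological entropy is a uniform limit of integrable diffeomorphisms.*

For diffeomorphisms this gives a characterization of zero entropy.

**Corollary 1.1.** *For a conservative diffeomorphism $f$ of class $C^{1+\alpha}$, the following properties are equivalent.*

1. *$f$ has zero topological entropy.*
2. *$f$ is a uniform limit of integrable diffeomorphisms.*
3. *$f$ is a uniform limit of Morse–Smale diffeomorphisms.*

Earlier results concern maps with almost no periodic points. Le Calvez approximated minimal $C^1$ diffeomorphisms of the torus, isotopic to the identity, by periodic ones [LC04]. Bramham did the same for smooth irrational pseudo-rotations of the disk, using pseudoholomorphic curves [Bra]. Le Calvez gave another proof, valid in class $C^1$ under a boundary condition [LC16]. Bramham and Zhang obtained smooth approximations on the annulus for generic rotation numbers [BZ]. In the negative direction, Brandenbursky and Khanevsky showed that autonomous Hamiltonian maps are not enough to approximate all zero entropy ones [BK].

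Two limitations should be kept in mind. As in [Bra] and [LC16], the convergence is only uniform, and the area form preserved by an approximating map depends on that map. We do not prove that it can be taken to be the original one.

### 1.2. Dehn twists and periodic annuli

Let $P$ be a finite $f$-invariant set. We say that $f$ is *tame on $P$* if its isotopy class relative to $P$ has no pseudo-Anosov (or Anosov) component. Zero entropy implies tameness on every $P$. When $\chi(S\setminus P)<0$, tameness means that some iterate is isotopic, relative to $P$, to a product of non-trivial powers of Dehn twists about disjoint non-parallel curves. We call these the *twist curves*. They are invariant only up to isotopy, but the next result turns them into dynamical objects.

**Theorem 2.** *Let $f$ be conservative with zero entropy, $P$ a finite invariant set with $\chi(S\setminus P)<0$, and $c$ a twist curve. There are infinitely many open annuli in $S\setminus P$, with cores isotopic to $c$, such that any two iterates of these annuli are equal or disjoint. Each annulus is periodic, and its return map preserves its two ends.*

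On the sphere, invariant annuli are provided by the structure theorem of Franks and Handel [FH], extended to homeomorphisms by Le Calvez and Tal [LT18]. Theorem 2 plays the role of that result in arbitrary genus.

### 1.3. A finite criterion

Béguin, Crovisier and Le Roux proved that triviality of a homeomorphism relative to a closed set can be tested on finite subsets [BCL]. Proximity to an integrable map can also be read from a finite set.

**Theorem 3.** *Let $\varepsilon>0$ be small enough, depending only on $S$. Let $f$ be a homeomorphism and $\mathcal T$ a triangulation whose triangles, and their images under $f$, have diameter less than $\varepsilon$. If the vertex set $P$ is invariant and $f$ is tame on $P$, then $f$ is $3\varepsilon$-close to an integrable diffeomorphism.*

### 1.4. Strategy for Theorem 1

By Theorem 3, it is enough to perturb $f$ so that it has a very dense finite invariant set on which it is tame. The difficulty is to create a periodic orbit through a given disk $V$ without creating a pseudo-Anosov braid.

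We look at the surface swept by the orbit of $V$, and distinguish two cases.

- If this surface carries a twist curve, Theorem 2 gives very thin periodic annuli crossing $V$. In a thin annulus the area provides an angular coordinate, in which $f$ is close to a rotation.
- Otherwise we close an orbit in an arbitrary way. Its braid may be pseudo-Anosov, but then it forces other orbits. Those which are extremal in homology have reducible braids, and by induction we reach a tame one. This orbit cannot have existed before the perturbation, so it meets $V$.

### 1.5. Organization of the paper

Theorem 2 is proved in section 2. Sections 3 and 4 treat the two cases above, and section 5 combines them. Theorem 3 is proved in section 6, and Theorem 1 and its corollary in section 7. The known results that we use are stated in the appendix.

# Part I. Periodic orbits

## 2. Realizing twist curves

In this section "area" may be any finite invariant measure with full support and no atoms.

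### 2.1. The annular cover

Let $h=f^q$ fix $P$ pointwise and be isotopic to a product of twists. Regard the points of $P$ as cone points of order $7$. Then $S=\mathbb H/\Gamma$ is a compact hyperbolic orbifold, in which we may take the twist curves to be geodesics.

Co-orient $c$, and call its lifts *gates*. Fix a gate $\ell$, a generator $\gamma$ of its stabilizer, and a lift $G$ of $h$ commuting with $\gamma$. The extension of $G$ to the circle at infinity induces a permutation $G_*$ of the lifts of the twist curves.

The map $G$ induces a homeomorphism, still denoted $h$, of the open annulus $Y=\mathbb H/\gamma$ and of its compactification $\overline Y$ by two circles. We use a horizontal coordinate on the universal cover of $\overline Y$ in which $\gamma$ is the unit translation. Rotation numbers for the lift $G$ are called *speeds*. The speeds $\rho_+$ and $\rho_-$ of the circles ahead of and behind $\ell$ differ by the exponent of the twist. Thus $\rho_+\neq\rho_-$.

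Any other lift $\ell'$ of a twist curve is disjoint from $\ell$ and from its own translates. Hence:

$(*)$ *The endpoints of $\ell'$ lie on the same boundary line, less than $1$ apart. Those of $G_*^n\ell'$ lie at $n\rho_\pm+O(1)$, the sign being that of the line.*

The projection $Y\to S$ has countable fibers, so it preserves the entropy of invariant probability measures. Therefore $h$ has zero entropy on $\overline Y$. The results of A.2(c) thus apply to $Y$. They also apply to a larger open annulus $Y'\supset\overline Y$, to which $h$ is extended as a product.

### 2.2. Traps

A *trap* is an open neighborhood $U$ of one end of $Y$, disjoint from a neighborhood of the other end, such that $h(U)\subset U$. The idea of using the twist to produce branching, in the next proof, is related to arguments of Le Calvez [LC22].

**Lemma 2.1.** *For every trap $U$, the set $U\setminus h(U)$ has zero area.*

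*Proof.* Suppose not. The *flux* $\operatorname{area}(U\setminus hU)-\operatorname{area}(hU\setminus U)$ is unchanged when $U$ is modified in a compact set. So we may assume that $U$ is connected and that its complement has no compact component. We may also assume that $U$ contains the end ahead of $\ell$.

Let $U(\ell)\subset\mathbb H$ be the lift of $U$, and define $U(b)$ for every gate $b$ by translation. This set is connected, and its frontier lies within a fixed distance $r_0$ of $b$. The closure of its complement in the closed disk is connected. Put
$$U^t(b)=G^{-t}\big(U(G_*^tb)\big),\qquad K^t(b)=\mathbb H\setminus U^t(b).$$
The points of $U^t(b)$ are those which have passed the gate $b$ at time $t$. These sets increase with $t$ and do not depend on the choice of the lift $G$.

Choose $L$ so that two gates separated by $L$ others are more than $2r_0+1$ apart. Write $a\ll b$ if $L$ gates separate $a$ from $b$, and the half-plane ahead of $b$ is contained in the half-plane ahead of $a$. This relation is invariant under $\Gamma$ and $G_*$, and implies $U^t(b)\subset U^t(a)$.

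Suppose that $\ell\ll b$ and $\ell\ll b'$, and that the endpoints of $b$ are more than $1$ away from those of $b'$. By $(*)$, $L$ gates separate $b$ from $b'$. Hence $U^s(b)\cap U^t(b')=\emptyset$ for all $s,t$. The symmetric statement holds for the sets $K^t$ and gates behind $\ell$.

*Step 1. There are gates $a\ll\ell\ll b\ll b'$ and $N\ge0$ such that $K^0(a)$ meets $U^N(b')$.*

By Poincaré recurrence, some orbit in $S$ visits the projection of $U\setminus hU$ infinitely often. A lift $z$ of its initial point therefore belongs to $U^n(e)\setminus U^{n-1}(e)$ for infinitely many pairs $(e,n)$ with $n\geq1$. The gates $e$ are distinct.

Take many of these gates, and a time $N$ at which $z$ has passed them all. For all but a bounded number of them, $z$ is behind $e$ and $G^Nz$ is ahead of $G_*^Ne$. For two such gates, the half-planes behind them intersect, and so do the half-planes ahead of them. They are therefore nested. We extract the required chain, and translate it so that its second gate is $\ell$.

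*Step 2. Let $r\ll e\ll e'$ be gates such that $K^0(r)$ meets $U^m(e')$. Then there are two pairs $e\ll e_i\ll e_i'$ $(i=1,2)$ such that $K^0(r)$ meets $U^{m+N'}(e_i')$. The gates $e_1,e_2$ are separated by $L$ gates and have disjoint half-planes ahead. The integer $N'$ is a constant.*

Translating, assume $e=\ell$. The closure of $K^0(r)$, together with a path in $U^m(e')$, forms a continuum $E$. It joins a point $x_-$ of the boundary line behind $\ell$ to a point $x_+$ of the line ahead. Step 1 gives a similar continuum $T$, built from $K^0(a)$ and $U^N(b')$.

The continuum $\gamma^kG^{-t}T$ joins $k-t\rho_-+O(1)$ to $k-t\rho_++O(1)$. Fix a large constant $n_0$. For $t=m$ or $t=m+n_0$, the interval between $x_-+t\rho_-$ and $x_++t\rho_+$ has length at least $n_0|\rho_+-\rho_-|/2$. Choose two integers $k$ in this interval, far from its endpoints and from each other. For each of them the ends of $E$ and $\gamma^kG^{-t}T$ are interlaced, so these continua meet.

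Write $a_k,b_k,b_k'$ for the images of $a,b,b'$ under $\gamma^kG_*^{-t}$. We have
$$K^0(r)\cap K^t(a_k)=\emptyset,\qquad U^m(e')\cap U^{t+N}(b_k')=\emptyset,$$
because the endpoints of the gates involved are far apart. Moreover
$$U^m(e')\cap K^t(a_k)\subset U^t(\ell)\cap K^t(\ell)=\emptyset.$$
So $K^0(r)$ meets $U^{t+N}(b_k')$. The two pairs $(b_k,b_k')$ are as required, with $N'=n_0+N$.

*Step 3. Entropy.* Start with $r=a$, $e=\ell$, $e'=b'$, and apply Step 2 along a binary tree of depth $j$. We obtain $2^j$ gates $e$ such that $U^n(e)$ meets $K^0(a)$, where $n=N+jN'$. They are separated by $L$ gates from one another, and from all their non-trivial translates under the stabilizer of $a$.

Each of these sets $U^n(e)$ meets the frontier of $K^0(a)$, which is compact modulo this stabilizer. We thus find $2^j$ points in a fixed compact subset of $\mathbb H$ whose images under $G^n$ are $1$-separated. Hence $G$ induces a map with positive entropy on a closed surface that finitely covers the orbifold. This contradicts the assumption on $f$. ∎

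### 2.3. Proof of Theorem 2

Lemma 2.1 applies to every iterate of $h$. So no essential simple closed curve of $Y$ is disjoint from its image under an iterate. By A.2(a), every rational number strictly between $\rho_-$ and $\rho_+$ is the speed of a periodic point of $Y$.

By A.2(c)(iii), the two ends of $Y$ are not in the same Birkhoff class. Hence some trap exists. By Lemma 2.1, the flux vanishes and the closure of this trap is invariant. Consequently the forward and backward orbits of a small collar of either end stay away from the other end. Since the flux vanishes, these two orbits have the same closure.

Let $X\subset Y$ be the open invariant set of points having a neighborhood with relatively compact orbit. By the previous paragraph, a point outside $X$ lies in the Birkhoff class of one of the ends. By A.2(c)(ii), the non-escaping points outside $X$ have at most two different speeds. The points of $X$ are non-wandering, so the speed is continuous on $X$.

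Let $\alpha$ be an irrational number between $\rho_-$ and $\rho_+$. Take a limit in $\overline Y$ of periodic points whose speeds tend to $\alpha$. By A.2(c)(i) in $Y'$, this point and its $\omega$-limit set have speed $\alpha$, so they lie in $Y$. Thus all these $\alpha$, with at most two exceptions, are speeds of points of $X$.

Let $X_\ell\subset\mathbb H$ be the lift of the part of $X$ where the speed is strictly between $\rho_-$ and $\rho_+$. Define $X_{\ell'}$ in the same way for every lift $\ell'$ of a twist curve. These sets are pairwise disjoint. Indeed, if $z\in X_\ell\cap X_{\ell'}$, then $G^nz$ stays at bounded distance from both $\ell$ and $G_*^n\ell'$. By $(*)$ its speed along $\ell$ is $\rho_\pm$, a contradiction. So $X_\ell/\gamma$ embeds in $S$, and it avoids the cone points. The lifts of $f$ permute the sets $X_{\ell'}$ and preserve the function
$$\sigma=\big|\text{speed}-\tfrac12(\rho_++\rho_-)\big|.$$

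Choose points $z_j\in X$ with irrational speeds, and intervals $I_j\ni\sigma(z_j)$ which are open and have disjoint closures in $(0,|\rho_+-\rho_-|/2)$. Let $\Omega_j$ be the component of $\sigma^{-1}(I_j)$ containing $z_j$. It is periodic.

On a periodic, connected, inessential open subset of $X$, all recurrent points have the same rational speed. By continuity the speed is constant there. So $\Omega_j$ is essential. Adding its compact complementary components gives an open annulus $B_j\subset X$. The same remark, applied to the components of $B_j\setminus\overline{\Omega_j}$, shows that $\sigma(B_j)\subset\overline{I_j}$.

Therefore the $B_j$ embed disjointly in $S\setminus P$. Their iterates under $f$ are fillings of essential components of the same kind, so they are equal or disjoint. A return map cannot exchange the ends of $B_j$, since this would change the sign of $\text{speed}-\frac12(\rho_++\rho_-)$. Finally the core of $B_j$ is homotopic to $c$ in the orbifold. As the cone orders are odd, the usual bigon argument shows that it is isotopic to $c$ in $S\setminus P$. ∎

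## 3. Closing orbits in a thin annulus

**Proposition 3.1.** *Let $f$ be conservative and $\varepsilon>0$. There is $\delta>0$ with the following property. Let $B$ be an open annulus of area less than $\delta$, such that $B,\dots,f^{r-1}(B)$ are disjoint and $f^r$ preserves $B$ and each of its ends. Then there is a homeomorphism $f'$, $\varepsilon$-close to $f$, such that $f'^r$ preserves a core curve of $B$ and has finite order on it. The map $f'$ differs from $f$ by an isotopy compactly supported in $\bigcup f^i(B)$.*

An *$\eta$-ladder* in $B$ consists of an oriented core curve $\gamma$ and finitely many disjoint proper lines joining the two ends, called *rungs*. The rungs have zero area, and each crosses $\gamma$ exactly once. The rungs, and the arcs of $\gamma$ between consecutive rungs, have diameter at most $\eta$.

We parametrize $\gamma$ by $\mathbb R/\mathbb Z$ so that the parameter interval between two rungs equals the proportion of the area of $B$ lying between them. Conservative maps respect this convention.

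**Lemma 3.2.** *Every annulus of small enough area contains an $\eta$-ladder.*

*Proof.* The complement of $B$ is very dense. Take a geodesic triangulation of mesh at most $\eta$, with no vertex in $B$ and with a vertex in each component of $S\setminus B$. The edges meet $B$ in disjoint proper lines. Choose a core $\gamma$ with the least number of crossings with these lines. It forms no bigon with them, so it crosses once each line joining the two ends, and no other line. It is not contained in a triangle, by the choice of the vertices. The lines it crosses are the rungs. ∎

**Lemma 3.3.** *Let $\gamma,\gamma'$ be the cores of two $\eta$-ladders in $B$, with the same orientation. Assume that $\eta$ and the area of $B$ are small. For every $\rho$ in some non-empty open interval, there is a homeomorphism $\varphi$ such that*
$$\varphi(\gamma(t))=\gamma'(t+\rho),\qquad d(\varphi,\mathrm{Id})\le22\eta,$$
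*and $\varphi$ is isotopic to the identity with compact support in $B$.*

*Proof.* In the universal cover, let $a(c)$ and $a'(c')$ denote the parameters of rungs $c,c'$ of the two ladders. Write $c\prec c'$ if they are disjoint and $c$ comes first.

Suppose $c_1\prec c_1'$ and $c_2'\prec c_2$. Translate the second pair so that $c_2'\prec c_2\prec c_1\prec c_1'$. Comparing areas gives $a'(c_2')-a(c_2)<a'(c_1')-a(c_1)$. These differences form a discrete set. Hence, for $\rho$ in an open interval,
$$c\prec c'\ \Rightarrow\ a(c)+\rho<a'(c'),\qquad c'\prec c\ \Rightarrow\ a'(c')<a(c)+\rho. \tag{1}$$

Let $D$ be the strip between two consecutive rungs of the second ladder. Let $H'$ be the union of these rungs and of the arc $\gamma'\cap D$. Each point of $\gamma$ is joined to $\gamma'$ by an arc of $\gamma$ and a rung. So $\gamma\cap D$ lies within $2\eta$ of $H'$.

Take the union of $\gamma\cup\gamma'$ with long compact subarcs of the rungs $c'$, thicken it slightly, and fill in the holes. We obtain a closed annulus $N\subset B$, cut by the rungs $c'$ into rectangles. Their boundaries have diameter at most $8\eta$. So do the rectangles, since they have small area. Choose coordinates $N=\mathbb R/\mathbb Z\times[-1,1]$ in which $\gamma'(t)=(t,0)$ and each $c'\cap N$ is vertical.

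Truncate each rung $c$ of the first ladder where it first reaches $\partial N$ on either side of $\gamma$. By the Schoenflies theorem, there is a homeomorphism $\varphi$ of $N$ sending $\gamma(t)$ to $(t+\rho,0)$, and each truncated rung to a vertical segment.

Work in the cover. Let $\Delta$ be the rectangle between two consecutive truncated rungs $c_1,c_2$. Let $H$ be the union of $c_1$, $c_2$ and the arc of $\gamma$ between them. Let $J$ be the smallest interval, with endpoints of the form $a'(c')$, such that $J\times[-1,1]$ contains $\Delta\cup\varphi(\Delta)$.

If a rung $c'$ misses $H$, then by (1) both $\Delta$ and $\varphi(\Delta)$ lie on the same side of it. So every rung with parameter interior to $J$ meets $H$. Hence $J\times[-1,1]$ has diameter at most $21\eta$ in $S$. Finally, extend $\varphi$ to thin collars of $N$ by linear interpolation between its boundary values and the identity. ∎

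*Proof of Proposition 3.1.* Choose very fine ladders in the annuli $f^i(B)$, $i\in\mathbb Z/r\mathbb Z$, with compatibly oriented cores $\gamma_i$. Their images under $f$ are still fine. Apply Lemma 3.3 to each pair $f\circ\gamma_i$, $\gamma_{i+1}$. This gives $f'$ such that $f'(\gamma_i(t))=\gamma_{i+1}(t+\rho_i)$. We choose the $\rho_i$ with rational sum. ∎

## 4. Closing orbits in the absence of twists

The next statement does not involve area or entropy. It extends to arbitrary surfaces the existence of monotone orbits, proved by Boyland on the annulus [Boy92] and by Parwani on the torus [Par].

**Proposition 4.1.** *Let $h$ be a homeomorphism of a closed surface $\Sigma$, and $k\ge1$. Call the fixed points of $h^k$* old *and the other periodic points* new. *Let $P_0$ be a finite invariant set of old points, non-empty if $\Sigma$ is the sphere. Assume that $h^k$ is isotopic to the identity relative to every finite invariant set $P\supset P_0$ of old points with $\chi(\Sigma\setminus P)<0$.*

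*If $h$ has a new orbit, then it has a new orbit $O$ such that $h$ is tame on $P_0\cup O$.*

Note that $h$ is tame on every finite invariant set of old points. Start with any new orbit $O$, and let $\phi$ be the Nielsen–Thurston representative relative to $P_0\cup O$. We assume that $\phi$ has a pseudo-Anosov component.

### 4.1. Reduction to a pseudo-Anosov map

A *free disk* of a component $Z$ is a disk bounded by a curve of $\partial Z$, lying outside $Z$ and disjoint from $P_0$.

Suppose that a pseudo-Anosov component $Z$ has a free disk $D$. The iterates of $D$ are equal or disjoint, and the return map permutes the points of $O\cap D$ cyclically. The component inside $D$ adjacent to $\partial D$ is thus a disk with at least two holes or marked points, which are permuted cyclically. By the Lefschetz formula it has an unmarked interior fixed point, which is a branch point if this component has finite order.

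By A.1(b), this point is realized by an orbit $O''$ of $h$, whose period is smaller than that of $O$. The class relative to $P_0\cup O''$ is obtained by replacing the iterates of $D$ by marked points. It still has a pseudo-Anosov component, so $O''$ is new. We replace $O$ by $O''$ and repeat. We call this process *cleaning*. When it stops, no pseudo-Anosov component has a free disk.

After cleaning, every pseudo-Anosov component contains points of $O$, since otherwise it would be a component of the class relative to $P_0$. So these components form a single cycle $Z,\dots,\phi^{r-1}(Z)$.

Collapse the boundary curves of $Z$. We get a closed surface $\bar Z$ with a pseudo-Anosov map $\psi$ induced by $\phi^r$. Let $F\subset\bar Z$ consist of the collapsed curves, the points of $P_0\cap Z$, and the interior points fixed by $\phi^k$. By A.1(b), every periodic orbit $O'$ of $\psi$ outside $F$ is realized by a new orbit of $h$. *It is therefore enough to find such an $O'$ with $\psi$ tame on $F\cup O'$.*

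There are three cases.

**(a) $\bar Z$ is a sphere and $|F|\le2$.** If $\psi$ exchanges two points of $F$, any fixed point of $\psi$ will do. Otherwise $F$ is contained in a set of two fixed points. Blow them up to get a closed annulus. By A.4 the rotation set has non-empty interior. Then A.2(b) gives a monotone orbit in the interior of the annulus, and we are done.

**(b) $\bar Z$ is a torus and $F=\emptyset$.** Then $r=1$ and $\psi^k$ has no fixed point. We put $m=k$.

**(c) $\chi(\bar Z\setminus F)<0$.** Let $P_1$ be the union of $P_0$ with the $\phi$-orbits of the interior points of $F$. The added points are realized by old points, so $\phi^k$ is isotopic to the identity relative to $P_1$. As $Z$ has no free disk, $Z\setminus P_1$ is incompressible in $\Sigma\setminus P_1$. It has negative Euler characteristic. So $r$ divides $k$, and for $m=k/r$ the map $\Psi=\psi^m$ is isotopic to the identity relative to $F=\operatorname{Fix}(\Psi)$.

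In cases (b) and (c), the data $(\psi,F,m)$ satisfy the assumptions of Proposition 4.1, and there is no old point outside $F$. We shall find an orbit $O'$ for which the situation is simpler.

### 4.2. An extremal orbit

Let $M$ be the mapping torus of $\psi$, blown up at $F$. Let $\tau\in H^1(M;\mathbb R)$ be the class of its fibration over the circle.

In case (b), put $\mathsf V=H_1(M;\mathbb R)$. The Lefschetz number of $\psi$ vanishes, so $\dim\mathsf V\ge2$.

In case (c), $\psi$ is isotopic relative to $F$ to a map $R$ of finite order. By A.1(b), $R$ has no branch point outside $F$. So $M$ is a circle bundle over $(\bar Z\setminus F)/R$. Let $\mathsf V$ be the first real homology group of this base. Its Euler characteristic is negative, so again $\dim\mathsf V\geq2$.

**Lemma 4.2.** *There is a non-zero rational linear form $\omega$ on $\mathsf V$ which is non-negative on all periodic orbits of $\psi$ outside $F$, and which vanishes on one of them.*

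*Proof.* Let $C\subset\mathsf V$ be the cone generated by the closed orbits of the suspension flow. By A.4, it has non-empty interior and is generated by finitely many of them.

We first check that orbits in $\partial M$ are not needed as generators. They occur only in case (c). Suppose such an orbit, above a point $a\in F$, has non-zero class. Consider the annular cover of $\bar Z\setminus F$ associated with $a$. It is compactified by the blow-up circle and by a circle at infinity. The natural lift of $\Psi$ is the identity on the latter, and has non-zero rotation number on the former. It preserves the pseudo-Anosov area, which is finite near $a$, so no essential curve is disjoint from its image under an iterate. By A.2(a) there are interior periodic orbits on the same ray of $\mathsf V$.

It remains to show that $C\ne\mathsf V$. Indeed a facet of $C$ then has dimension at least $1$, so it contains a generator, and $\omega$ is an equation of this facet. In case (b), the form $\tau$ is positive on all orbits, and we are done.

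In case (c), suppose that $C=\mathsf V$. The set $F$ is a maximal unlinked set for $\Psi$ in the sense of [BCL]. Let $\mathcal F$ be a transverse foliation on $\bar Z\setminus F$, given by A.3. The trajectory of each periodic point outside $F$ is homotopic to a loop positively transverse to $\mathcal F$.

Let $K$ be the complement of small disjoint open disks around the points of $F$. Periodic points are dense, and the lifted leaves are Brouwer lines. By compactness, we can choose finitely many of these loops so that every leaf meeting $K$ crosses one of them. As $C=\mathsf V$, we can add further orbits, and choose positive weights, so that the total class in $\mathsf V$ vanishes. We use all points of each $\psi$-orbit, with equal weights. The resulting cycle then has an $R$-invariant class in $H_1(\bar Z\setminus F;\mathbb R)$, so this class is zero.

The cycle therefore has a dual function $\delta$. It is bounded, locally constant off the loops, and zero near $F$. Along a leaf, $\delta$ is monotone and jumps by a definite amount at each crossing. So each leaf crosses the loops finitely many times, and no leaf accumulates on $K$.

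Each half-leaf thus ends up in one of the small disks. By the Poincaré–Bendixson theorem, it accumulates either on the point of $F$ or on a closed leaf around it. Such a closed leaf would lift to an essential curve disjoint from its image in the annular cover considered above, which is impossible. So $\delta$ vanishes at both ends of every leaf. This is absurd for a leaf that crosses the loops. ∎

**Lemma 4.3.** *If $O'$ is a periodic orbit outside $F$ with $\omega(O')=0$, then the class of $\psi$ relative to $F\cup O'$ is not pseudo-Anosov.*

*Proof.* Assume that it is. View $\omega$ as a non-zero cohomology class on the mapping torus $N=M\setminus O'$. By A.1(b), the interior closed orbits of the pseudo-Anosov flow of $N$ are realized by orbits of $\psi$. So $\omega$ is non-negative on them. By A.4, the Thurston norm of $N$ satisfies
$$\|\tau+s\omega\|=\|\tau\|+s\|\omega\|\quad(s\geq0),\qquad \|\omega\|>0.$$

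For small rational $s$, the class $\tau+s\omega$ defines a fibration of $M$ transverse to $O'$, and in case (c) also to the circle fibers. Its norm in $N$ is the sum of two terms. The first is the number $(\tau+s\omega)(O')$ of punctures. The second is minus the Euler characteristic of the fiber in $M$, normalized homogeneously. This term is zero in case (b), and in case (c) it is proportional to the value of the class on a circle fiber. Neither term depends on $s$. This is a contradiction. ∎

### 4.3. End of the proof of Proposition 4.1

Take an orbit $O'$ as in Lemma 4.2. If $\psi$ is tame on $F\cup O'$, we are done. Otherwise, run the construction of section 4.1 for the data $(\psi,F,m)$, starting from $O'$. Cleaning replaces $O'$ by an orbit with proportional homology class, so $\omega$ still vanishes on it.

By Lemma 4.3, the resulting pseudo-Anosov component is a proper subsurface of $\bar Z$. It has no free disk, and there are no old points outside $F$. So the integer $3\operatorname{genus}(\bar Z)-3+|F|$ is strictly smaller for the new pair $(\bar Z,F)$. This integer is non-negative in cases (b) and (c). After finitely many steps we therefore reach a tame orbit or case (a). ∎

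## 5. Dense tame sets

**Proposition 5.1.** *Let $f$ be conservative with zero entropy, and let $U_1,\dots,U_l$ be open disks. Arbitrarily close to $f$ there is a homeomorphism $f'$ which is tame on some finite invariant set meeting every $U_i$.*

We shall assemble tame pieces with the following remark.

**Lemma 5.2.** *Let $P_0\subset P$ be finite invariant sets of a homeomorphism $h$ of a closed surface $\Sigma$, with $h$ tame on $P_0$. Assume that $P\setminus P_0$ is covered by finitely many disjoint connected open subsurfaces of finite type in $\Sigma\setminus P_0$, permuted by $h$. Assume that each of them, $W$, contains a loop that is not contractible in $\Sigma\setminus P_0$, and that the return map on $W\setminus P$ has no pseudo-Anosov component. Then $h$ is tame on $P$.*

*Proof.* Choose large compact cores of these subsurfaces. Their boundary curves are periodic up to isotopy relative to $P$. So a pseudo-Anosov component $Z$ can be isotoped into a core or off all the cores. The first case is excluded by assumption.

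In the second case $Z$ contains no point of $P\setminus P_0$. It has no free disk, since such a disk would contain a point of $P\setminus P_0$, hence a whole core. So $Z$ is a pseudo-Anosov component of the class relative to $P_0$, a contradiction. ∎

*Proof of Proposition 5.1.*

*Step 1. Disjoint domains.* Let $P_0$ be a finite invariant set meeting each $U_i$ that contains a periodic point. Take it non-empty if $S$ is the sphere.

Choose a small disk in each remaining $U_i$. Whenever the orbits of two such disks $V,V'$ meet, replace both by a small disk in some $V\cap f^j(V')$. We end with disks $V_1,\dots,V_s$ without periodic points and with pairwise disjoint orbits. Each remaining $U_i$ contains an iterate of some $\overline{V_j}$. This last property persists for $f'$ close to $f$. So it suffices to create a periodic orbit through each $V_j$.

Call *domains* the components of the orbits of the $V_j$. By recurrence there are finitely many, and $f$ permutes them. Suppose all loops of a domain are contractible in $S\setminus P_0$. Then filling this domain gives a periodic open disk, which contains a periodic point by A.3. We add its orbit to $P_0$. Thus we may assume that every domain contains a loop that is not contractible in $S\setminus P_0$.

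*Step 2. Finite type.* Fix $V=V_j$. Let $W$ be the domain containing $V$, and $g$ its return map. The end compactification $\hat W$ is a closed surface, and all periodic points of $g$ on it are ends.

Call an end a *hole* if it is cut off by a curve of $W$ bounding, on the side of that end, a disk of $S$ disjoint from $P_0$ and from the other domains. All but finitely many ends are holes.

Let $E$ be a finite invariant set of ends containing all those which are not holes. Let $W_E$ be the union of $W$ with the components of $S\setminus W$ corresponding to the ends outside $E$. This is a $g$-invariant open surface of finite type. It avoids $P_0$, and the surfaces obtained in this way from distinct domains are disjoint.

Collapsing the added components gives a homotopy equivalence $W_E\to\hat W\setminus E$ commuting with $g$. The same holds after removing finitely many points of $W$. So the mapping classes on these two surfaces can be identified. They are tame, because $g$ has zero entropy on the end compactification of $W_E$.

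*Step 3. Closing.* Suppose first that, for some choice of $E$ with $\chi(W_E)<0$, the class of $g$ has infinite order. Then it has a twist curve. Theorem 2, applied to the end compactification of $W_E$, gives infinitely many disjoint periodic essential annuli in $W_E$.

Each annulus meets $W$, so one of its iterates meets $V$. Hence infinitely many parallel annuli meet $V$, and their areas tend to zero. Proposition 3.1 gives a core curve in each thin one. Since $V$ is connected, all but at most two of these cores meet $V$.

We thus get an arbitrarily small perturbation, supported in the orbit of $W_E$, with a periodic orbit $O$ through $V$. It lies on a core curve that is pointwise fixed by an iterate. By Lemma 5.2, applied to the iterates of the annulus, the new return map is tame on $W_E\setminus O$.

Suppose now that all these classes have finite order. If some $E$ satisfies $\chi(W_E)<0$, fix it and let $k$ be the order of the class. For any larger $E'$, the class of $g^k$ on $\hat W\setminus E'$ has finite order and becomes trivial on $\hat W\setminus E$. It is therefore trivial, by A.1(c). In particular $g^k$ fixes all periodic points of $\hat W$.

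If no such $E$ exists, then $\hat W$ is a torus without periodic points, or a sphere with one or two. We let $E$ be the set of these points, and $k=2$.

In both situations, choose a tiny disk $V'\subset V$ whose closure is disjoint from its first $k$ iterates under $g$. By recurrence, a perturbation $g'$ supported in $V'$ has a periodic orbit through $V'$. The maps $g'^k$ and $g^k$ have the same fixed points, and $g'$ is isotopic to $g$ relative to them. So Proposition 4.1 applies to $(g',E,k)$ on $\hat W$. It gives a new orbit $O$ such that $g'$ is tame on $E\cup O$. As $g$ has no new orbit, $O$ must meet $V'$.

*Step 4. Conclusion.* The perturbations made for the different $V_j$ have disjoint supports. The resulting map $f'$ is isotopic to $f$ relative to $P_0$. Apply Lemma 5.2 to the surfaces $W_E$ and their iterates. It shows that $f'$ is tame on the union of $P_0$ and the orbits we have created. ∎

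# Part II. Integrable maps

## 6. Straightening a tame homeomorphism

We prove Theorem 3. We shall build an integrable model, and draw $\mathcal T$ in it so that the image of an edge meets no edge that it is not forced to meet.

### 6.1. Normal forms

The map $f$ is isotopic relative to $P$ to a map $g_0$ of the following form. The surface is the union of annuli $N_j=\mathbb R/\mathbb Z\times[0,1]$ around the twist curves, and of a subsurface $Q$. The annuli are permuted by affine maps. The surface $Q\setminus P$ has a hyperbolic metric, with cusps at $P$ and geodesic boundary components of length $1$. On it, $g_0$ is an isometry $R$ with $R^m=\mathrm{Id}$.

On $N_j$, the map $g_0^m$ is a non-trivial twist. We put $s_j=1$ if it pushes to the left the far end of an arc crossing $N_j$, and $s_j=-1$ otherwise.

An *orthogeodesic* is a geodesic of $Q$ whose ends are cusps or are perpendicular to $\partial Q$. Every essential arc between points of $P$ is homotopic to a unique concatenation of orthogeodesics and of affine segments crossing annuli. This is its *normal form*, and $g_0$ respects normal forms. We call *lines* the lifts of normal forms to the universal cover of $S\setminus P$.

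**Lemma 6.1.** *Consider two lines whose endpoints at infinity are not interlaced. Their orthogeodesics are disjoint or equal. If both cross a lifted annulus, they meet each of its boundary components in the order of their endpoints on that side, unless the adjacent orthogeodesics are equal.*

*Proof.* An orthogeodesic is determined by its two terminal objects, which are cusps or boundary lines. Two distinct orthogeodesics with a common terminal object are disjoint. If they cross, their four terminal objects alternate, and so do the endpoints of the lines. If they start from the same boundary line, their feet and their other terminal objects come in the same order. ∎

### 6.2. Ordering the passages

A *passage* $\mu$ is an oriented line together with one of its orthogeodesics, considered up to deck transformations. Let $\mu,\mu'$ be passages along the same oriented orthogeodesic, lifted so that they share it. Write $\mu<\mu'$ if the lines are distinct, not interlaced, and $\mu'$ is on the left. Write $\mu\ll\mu'$ if moreover they have no common endpoint. The map $g_0$ preserves these relations. The edges of $\mathcal T$ have finitely many passages.

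An oriented orthogeodesic $c$ is *drifting* if all its images under $R$ occur in edges of $\mathcal T$, and it goes from an annulus with $s_j=-1$ to one with $s_j=1$. Put $\sigma(c)=1$ in that case, $\sigma(c)=-1$ if the reverse of $c$ is drifting, and $\sigma(c)=0$ otherwise. This function is $R$-invariant. For a passage $\mu$ along $c$ we write $\sigma(\mu)=\sigma(c)$.

**Lemma 6.2.** *There is a real function $\pi$ on the passages of $\mathcal T$, odd under reversal, such that*
$$\mu<\mu'\ \Rightarrow\ \pi(\mu)<\pi(\mu'),\qquad \mu\ll g_0^{\,k}\mu'\ \Rightarrow\ \pi(\mu)<\pi(\mu')+k\,\sigma(\mu)\quad(k=\pm1).$$

*Proof.* A finite system of strict difference inequalities has a solution if the constants have positive sum along every cycle. Here a cycle gives $\mu\ll g_0^n\mu$, where $n\ne0$ is the sum of the exponents $k$. The orthogeodesic $c$ of $\mu$ is fixed by $R^n$, and all its images occur in $\mathcal T$.

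Iterating, $\mu\ll g_0^{nm}\mu$. Consider the lift of $g_0^m$ which is the identity on the lifted component of $Q$ containing $c$. It fixes the cusps of this component, so both ends of $c$ lie on $\partial Q$. Beyond each adjacent annulus, it moves all points at infinity in the direction of the twist. The forward endpoint of $\mu$ therefore moves to the left exactly when the terminal annulus has $s_j=1$. The backward endpoint moves to the left exactly when the initial annulus has $s_j=-1$.

Hence $\sigma(c)$ is the sign of $n$, and the sum $n\sigma(c)$ is positive. So the system has a solution $\pi$. If $\bar\mu$ denotes the reversed passage, then $\mu\mapsto-\pi(\bar\mu)$ is another solution. We take their average. ∎

### 6.3. The model

Give $Q$ its conformal smooth structure, and glue the annuli using Fermi coordinates. Choose an $R$-invariant area form on $Q$ which, near $\partial Q$, extends the product forms of the annuli.

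The drifting orthogeodesics are disjoint, and they project to embedded arcs of $Q/R$ avoiding the cone points. Working in this quotient, choose an $R$-invariant Morse function $H$ on $Q$ with the following properties.

- It is critical at every point of $P$.
- It equals $s_j(1-\operatorname{dist}(\cdot,\partial Q))$ near $\partial N_j$.
- It has positive derivative along each drifting orthogeodesic.

Let $(\phi^t)$ be its Hamiltonian flow, with the sign chosen so that it crosses drifting orthogeodesics towards the left. It rotates each boundary component rigidly. Define $g_t=\phi^t\circ R$ on $Q$, and extend it affinely to the annuli, continuously in $t$.

Extend $H$ to each $N_j$ as a function of the second coordinate, symmetric about $1/2$ and with a single non-degenerate critical circle. We use the same extension on annuli with the same sign. Then $g_t$ preserves $H$ and the area form.

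Near an annulus, $g_t$ is a translation or a flip of the first coordinate, by an amount depending piecewise affinely on the second. Smoothing this dependence shows that $g_t$ is a uniform limit of integrable diffeomorphisms. The same holds for every topological conjugate of $g_t$, since surface homeomorphisms are uniform limits of diffeomorphisms.

### 6.4. Proof of Theorem 3

For small $t>0$ and each edge $e$, modify the normal form of $e$ into an arc $e^t$. Each passage $\mu$ along an orthogeodesic $c$ is displaced as follows.

- If $c$ is drifting, replace it by $\phi^{t\pi(\mu)}(c)$.
- If $\sigma(c)=0$ and $c$ has both ends on $\partial Q$, replace it by the equidistant arc at signed distance $\sqrt t\,\pi(\mu)$ to its left.
- If $c$ ends in a cusp, push its passages slightly apart in the order $<$, keeping their endpoints in $P$ fixed. The size of the push tends to zero with $t$.

Join the displaced pieces by affine segments in the annuli. By Lemma 6.1 and the first inequality of Lemma 6.2, the arcs $e^t$ are simple and have disjoint interiors. They are homotopic to the edges, so there is a homeomorphism $u$ fixing $P$ with $u(e)=e^t$ for every $e$.

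**Claim 6.3.** *For small $t$, if two closed edges satisfy $f(e)\cap e'=\emptyset$, then $g_t(e^t)\cap e'^{\,t}=\emptyset$.*

*Proof.* The arc $g_t(e^t)$ is a small displacement of the normal form of $f(e)$, and it is affine in the annuli. The lifts of $f(e)$ and $e'$ are not interlaced and have no common endpoint. By Lemma 6.1, we only have to check that common orthogeodesics are displaced in the right order.

Such an orthogeodesic has no cusp. It carries passages $g_0\mu$ and $\mu'$, and we may orient it so that $g_0\mu\ll\mu'$. Lemma 6.2 gives $\pi(\mu)+\sigma(\mu)<\pi(\mu')$.

If $\sigma(\mu)=0$, the two displacements are $\sqrt t\,\pi(\mu)+O(t)$ and $\sqrt t\,\pi(\mu')$. Otherwise, measured in flow time towards the left, they are $t(\pi(\mu)+\sigma(\mu))$ and $t\pi(\mu')$. In both cases the order is the right one. ∎

Put $g=u^{-1}g_tu$. It agrees with $f$ on $P$, and $g(e)$ meets only edges that meet $f(e)$. So $g(e)$ is contained in the union of the triangles meeting $f(e)$.

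Let $x$ be a point of a triangle $\Delta$. Then $g(\partial\Delta)$ lies in the ball of radius $2\varepsilon$ around $f(x)$. The disk $g(\Delta)$ contains only three points of $P$, so it cannot contain the complement of this ball. Thus it lies in the ball, and $d(f,g)\le2\varepsilon$. By section 6.3, $g$ is a uniform limit of integrable diffeomorphisms. ∎

## 7. Proofs of the main statements

*Proof of Theorem 1.* Fix a small $\varepsilon>0$. Choose $\eta<\varepsilon$ such that $f$ maps sets of diameter at most $\eta$ to sets of diameter less than $\varepsilon/2$. Every dense enough finite set is the vertex set of a geodesic triangulation of mesh at most $\eta$, for instance a Delaunay triangulation.

Proposition 5.1 gives a map $f'$, $\varepsilon/4$-close to $f$, which is tame on such a set. Theorem 3 applies to $f'$. So $f$ is $4\varepsilon$-close to an integrable diffeomorphism. ∎

*Proof of Corollary 1.1.* Theorem 1 shows that 1 implies 2.

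To obtain 3, compose one of the integrable maps built in section 6 with a short time of the gradient flow of its first integral. The first integral becomes a Lyapunov function, strict outside its critical set. The isolated critical points become hyperbolic and the critical circles normally hyperbolic. A further small perturbation makes the circle maps Morse–Smale and the invariant manifolds transverse.

Conversely, if $f$ has positive entropy, it has a hyperbolic horseshoe [Kat80]. Then every homeomorphism uniformly close to $f$ has positive entropy, which excludes 2 and 3. ∎

## Appendix A. Known results on surface dynamics

### A.1. Nielsen–Thurston theory

Let $P$ be a finite invariant set of $h$ with $\chi(\Sigma\setminus P)<0$. Let $\phi$ be the Nielsen–Thurston representative of $h$ relative to $P$.

**(a)** If $\phi$ has a pseudo-Anosov component, then $h$ has positive entropy [Boy94].

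**(b)** (Isotopy stability [AF, Hal, Boy99].) Let $X$ be a finite $\phi$-invariant set disjoint from $P$. Assume that each of its points is interior to a pseudo-Anosov component, or is an interior branch point of a finite order component. Then $X$ is *realized* by a finite $h$-invariant set $X'$. This means that some homeomorphism, isotopic to the identity relative to $P$, maps $X$ to $X'$ and conjugates the class of $\phi$ relative to $P\cup X$ to that of $h$ relative to $P\cup X'$.

**(c)** A mapping class of finite order contains a homeomorphism of finite order. On a surface of negative Euler characteristic, a homeomorphism of finite order isotopic to the identity is the identity.

### A.2. Annulus homeomorphisms

All maps here are isotopic to the identity.

**(a)** (Poincaré–Birkhoff, Kerékjártó; see [Gui].) On a closed annulus, let $p/q$ lie strictly between the two boundary rotation numbers. Then either there is a periodic point of rotation number $p/q$, or some essential simple closed curve is disjoint from its image under the $q$-th iterate.

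**(b)** (Boyland [Boy92].) On a closed annulus, every rational number in the rotation set is the rotation number of a monotone periodic orbit, that is, one with the braid type of a rigid rotation.

**(c)** (Le Calvez–Tal [LT22], Theorems A and B and Proposition D.) Compactify an open annulus by its two ends. There is a *Birkhoff connection* from $x$ to $y$ if every neighborhood of $x$ has a positive iterate meeting any given neighborhood of $y$. *Birkhoff classes* are defined by cycles of such connections. A point is *non-escaping* if its $\omega$-limit set in the annulus is non-empty. Assume there is no topological horseshoe, which holds in the absence of compact invariant sets with positive entropy. Then:

1. Every non-escaping point has a rotation number, shared by the non-escaping points of its $\omega$-limit set. The rotation number is continuous on the set of non-wandering non-escaping points.
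2. The non-escaping points of a Birkhoff class have the same rotation number.
3. If two different rotation numbers occur, the two ends are not in the same Birkhoff class.

These three assertions are referred to as (i), (ii) and (iii).

### A.3. Brouwer theory

An orientation-preserving homeomorphism of an open disk which preserves a finite area has a fixed point.

Let $\Psi$ be a fixed point free homeomorphism of a surface, given with an isotopy from the identity. By Le Calvez's theorem [LC05], there is an oriented foliation such that every trajectory is homotopic, with fixed endpoints, to a positively transverse path. In the universal cover, every leaf is a *Brouwer line*: it separates its image from its preimage.

### A.4. The cone of a pseudo-Anosov flow

Let $N$ be the mapping torus of a pseudo-Anosov map, blown up at its marked points. The closed orbits of the suspension flow generate a cone with non-empty interior in $H_1(N;\mathbb R)$. This cone is generated by finitely many of them, and the interior orbits generate a dense subcone.

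The Thurston norm of $N$ is non-degenerate, and it is linear on the dual cone. On the class of a fibration, it equals minus the Euler characteristic of the fiber. See Fried [Fri79, Fri82] and Thurston [Thu].

## References

[AF] D. Asimov, J. Franks, Unremovable closed orbits, *Lecture Notes in Math.* 1007 (1983).

[BCL] F. Béguin, S. Crovisier, F. Le Roux, Fixed point sets of isotopies on surfaces, *J. Eur. Math. Soc.* 22 (2020).

[BK] M. Brandenbursky, M. Khanevsky, $C^0$-gap between entropy-zero Hamiltonians and autonomous diffeomorphisms of surfaces, arXiv:2105.15038.

[Boy92] P. Boyland, Rotation sets and monotone periodic orbits for annulus homeomorphisms, *Comment. Math. Helv.* 67 (1992).

[Boy94] P. Boyland, Topological methods in surface dynamics, *Topology Appl.* 58 (1994).

[Boy99] P. Boyland, Isotopy stability of dynamics on surfaces, *Contemp. Math.* 246 (1999).

[Bra] B. Bramham, Periodic approximations of irrational pseudo-rotations using pseudoholomorphic curves, *Ann. of Math.* 181 (2015).

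[BZ] B. Bramham, Z. Zhang, On pseudo-rotations of the annulus with generic rotation number, arXiv:2301.04486.

[FH] J. Franks, M. Handel, Entropy zero area preserving diffeomorphisms of $S^2$, *Geom. Topol.* 16 (2012).

[Fri79] D. Fried, Fibrations over $S^1$ with pseudo-Anosov monodromy, *Astérisque* 66–67 (1979).

[Fri82] D. Fried, The geometry of cross sections to flows, *Topology* 21 (1982).

[Gui] L. Guillou, Théorème de translation plane de Brouwer et généralisations du théorème de Poincaré–Birkhoff, *Topology* 33 (1994).

[Hal] T. Hall, Unremovable periodic orbits of homeomorphisms, *Math. Proc. Cambridge Philos. Soc.* 110 (1991).

[Kat] A. Katok, Open problems in elliptic dynamics, problem list.

[Kat80] A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, *Publ. Math. IHÉS* 51 (1980).

[LC04] P. Le Calvez, Ensembles invariants non enlacés des difféomorphismes du tore et de l'anneau, *Invent. Math.* 155 (2004).

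[LC05] P. Le Calvez, Une version feuilletée équivariante du théorème de translation de Brouwer, *Publ. Math. IHÉS* 102 (2005).

[LC16] P. Le Calvez, A finite dimensional approach to Bramham's approximation theorem, *Ann. Inst. Fourier* 66 (2016).

[LC22] P. Le Calvez, Conservative surface homeomorphisms with finitely many periodic points, *J. Fixed Point Theory Appl.* 24 (2022).

[LT18] P. Le Calvez, F. Tal, Forcing theory for transverse trajectories of surface homeomorphisms, *Invent. Math.* 212 (2018).

[LT22] P. Le Calvez, F. Tal, Topological horseshoes for surface homeomorphisms, *Duke Math. J.* 171 (2022).

[Par] K. Parwani, Monotone periodic orbits for torus homeomorphisms, *Proc. Amer. Math. Soc.* 133 (2005).

[Thu] W. Thurston, A norm for the homology of 3-manifolds, *Mem. Amer. Math. Soc.* 59 (1986).
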